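\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\bks}{\backslash}

\begin{document}

\title{External zonotopal algebra and essential covers of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}
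\maketitle

{\footnotesize
\noindent{\bf Key words.} Essential covers, hyperplane arrangements, zonotopal
algebra, products of linear forms, permanents, logarithmic forms, polynomial
interpolation.

\smallskip
\noindent{\bf AMS subject classification.} 05D40, 52C35, 05B35, 15A15, 14F40,
41A63.\par}

\begin{abstract}
We prove that the smallest essential cover of $\{0,1\}^n$ has exactly
$\lceil n/2\rceil+1$ hyperplanes. This settles a problem of Linial and
Radhakrishnan. The result follows from a sharp inequality for irredundant
covers of finite boxes in characteristic zero. The main step is a
non-vanishing theorem for the external zonotopal space, obtained by adjoining
an auxiliary basis to the matroid and assigning an integer to each flat.
\end{abstract}

\section{Introduction}

{\bf General.} Two parallel hyperplanes suffice to cover the vertices of the
cube $\{0,1\}^n$, but the obvious such pair ignores all the variables except
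one. The covering problem becomes substantial when one asks that no hyperplane
be superfluous and that no variable be ignored.

\begin{definition}
Let $\K$ be a field, and let $S=S_1\times\cdots\times S_n\subset\K^n$ be a
{\bf box}, i.e., a product of finite non-empty sets. A set of affine
hyperplanes is an {\bf essential cover} of $S$ if
\begin{itemize}
\item[(i)] its union contains $S$,
\item[(ii)] no proper subset of it has property (i), and
\item[(iii)] each of the $n$ variables has a non-zero coefficient in the
equation of at least one of the hyperplanes.
\end{itemize}
We write $e(n)$ for the least size of an essential cover of
$\{0,1\}^n\subset\R^n$.
\end{definition}

The analogous problem for covers by subcubes is solved by Tarsi's lemma
\cite{AL}: a minimal unsatisfiable CNF formula has more clauses than
variables. The problem for hyperplanes was posed in \cite{LR05}.
{\it The purpose of this paper is to determine $e(n)$.}

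\bigskip\noindent
{\bf Essential covers, earlier bounds.} The paper that introduced the problem
left a gap between $\sqrt n$ and $n$:

\begin{theorem}[\cite{LR05}]\label{thmLR}
$\frac12(\sqrt{4n+1}+1)\le e(n)\le\lceil n/2\rceil+1$.
\end{theorem}

The lower bound was raised to order $n^{0.52}$ by Yehuda and Yehudayoff
\cite{YY}, and to order $n^{5/9}/(\log n)^{4/9}$ by Araujo, Balogh and Mattos
\cite{ABM}. The best general bound known to us is the following one, of
Sauermann and Xu.

\begin{theorem}[\cite{SX}]
For large $n$, $e(n)\ge 10^{-2}\,n^{2/3}/(\log n)^{2/3}$.
\end{theorem}

These three improvements rest on Bang's plank lemma and on
anti-concentration. Linear bounds were available under extra assumptions.
Saxton \cite{S} proved that $n+1$ hyperplanes are needed if all the
coefficients of the variables are non-negative. If all these coefficients are
non-zero, then at least $n/2+1$ hyperplanes are needed \cite{IKV}.

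The polynomial method explains why signs matter. A cover forces certain
permanents of the coefficient matrix to vanish. Permanents of non-negative
matrices involve no cancellation, while general ones do. Our task is to show
that the relevant permanents cannot all vanish together.

\bigskip\noindent
{\bf External zonotopal algebra.} Let $X\subset\C^m$ be a finite multiset.
For $x\in X$ and $Z\subset X$, set
$$p_x(t):=x\cdot t=\sum_{j=1}^m x(j)\,t_j,\qquad p_Z:=\prod_{x\in Z}p_x.$$
The {\bf external space} of $X$, \cite{PSS,HR}, is
$$\calP_+(X):=\Span\{p_Z\mid Z\subset X\}.$$
By the product rule, it is invariant under differentiation. The permanents
above are the numbers $D^\alpha p_Z(0)$, where $X$ is the multiset of columns
of the coefficient matrix. Thus we need to know when the functional
$p\mapsto D^\alpha p(0)$ is non-zero on $\calP_+(X)$.

Our approach to this question resembles the construction of Li and Ron \cite{LiR},
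which extends that of Holtz and Ron \cite{HR}. There, one adjoins to $X$ an
auxiliary set $Y$ and works with the set $\B(X\cup Y)$ of bases of the enlarged
matroid. An integer assignment $\kappa$ on the flats selects the relevant
bases. The polynomials indexed by these bases are then tested against a dual
space of differential operators.

We also use an auxiliary set, an assignment, and an indexing by
$\B(X\cup Y)$, with two differences. Our $Y$ is not in general position: it is the
coordinate basis in which the operator $D^\alpha$ is written. Also, our
$\kappa$ takes both signs. It records the zeros and poles of a rational
function, and the proof turns on the flats at which it is positive.

\bigskip\noindent
{\bf Our setup.} The hypothesis that we impose on $X$ concerns only the
positions of the non-zero entries.

\begin{definition}\label{defadm}
Let $\alpha\in\mathbb{Z}_{\ge0}^m$, and put
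\begin{equation}\label{defbeta}
\beta:=(\alpha_1,\ \alpha_2+1,\ \ldots,\ \alpha_m+1).
\end{equation}
We say that $X$ is {\bf $\alpha$-admissible} if it contains disjoint
submultisets $X_1,\ldots,X_m$ such that $\#X_j=\beta_j$, and $x(j)\ne0$ for
every $x\in X_j$.
\end{definition}

\begin{theorem}\label{thmP}
If $X$ is $\alpha$-admissible, then $D^\alpha p_Z(0)\ne0$ for some
$Z\subset X$.
\end{theorem}

\begin{example}\label{eg1}
Let
$$X=\begin{pmatrix}1&1&0\\1&-1&1\end{pmatrix}=:(x_1,x_2,x_3),\qquad
\alpha=(1,1).$$
Then $X$ is $\alpha$-admissible, with $X_1=\{x_1\}$ and $X_2=\{x_2,x_3\}$. In
$p_{x_1}p_{x_2}=t_1^2-t_2^2$ the monomial $t_1t_2$ cancels, so the first two
columns do not suffice. It survives in $p_{x_1}p_{x_3}=t_1t_2+t_2^2$.
\end{example}

Theorem \ref{thmP} leads to our main result.

\begin{theorem}\label{thmmain}
Let $\K$ have characteristic zero. If an essential cover of
$S_1\times\cdots\times S_n\subset\K^n$ consists of $k$ hyperplanes that fall
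into $m$ parallel classes, then
\begin{equation}\label{mainineq}
\sum_{i=1}^n(\#S_i-1)\le k+m-2.
\end{equation}
\end{theorem}

For the cube, (\ref{mainineq}) gives $n\le 2k-2$. This matches the upper bound
in Theorem \ref{thmLR}:

\begin{corollary}\label{cormain}
For every $n\ge1$,
$$e(n)=\lceil n/2\rceil+1.$$
\end{corollary}

\noindent We add four comments.

1. Equality in (\ref{mainineq}) is attained on a cube for every $k\ge2$ and
every $1\le m\le k$ (Example \ref{egsharp}).

2. The assumption on the characteristic is needed. In characteristic $p$, the
$p$ hyperplanes $v_1+\cdots+v_n=c$, $c\in\mathbb{F}_p$, form an essential cover
of $\{0,1\}^n$ for every $n\ge p-1$.

3. The geometric tools in \S2 are classical. Their combination in Lemmas
\ref{lemvanish} and \ref{lemshift} is the one that Esnault, Schechtman and
Viehweg \cite{ESV} used to compute the cohomology of local systems. Here it is
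applied with integer weights, to a single cohomology class. Other connections
between zonotopal spaces and the varieties of \S2 are developed in \cite{CL}.

4. The passage from permanents to uncovered points in \S3 is the method of Alon
and Tarsi \cite{AT,A}. The deficiency argument in \S4 follows the pattern of
Tarsi's lemma \cite{AL}. To our knowledge, the proposal to attack essential
covers through permanents is due to Saxton \cite{S}. Conditions on supports
also drive Yu's work on permanents in characteristic three \cite{Yu2}.

\section{Construction and analysis of the assignment $\kappa$}

This section is devoted to the proof of Theorem \ref{thmP}. Discarding vectors,
we may assume that $X$ is the disjoint union of $X_1,\ldots,X_m$. In
particular, $0\notin X$ and $\#X=|\beta|$. If $m=1$, then $Z=X$ has the
required property. So we assume that
$$d:=m-1\ge1.$$

Let $Y=\{y_1,\ldots,y_m\}$ be the standard basis of $\C^m$, so that
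$p_{y_j}=t_j$, and let $X':=X\cup Y$ (a union of multisets). For
$B\in\B(X')$, define $\alpha^B\in\mathbb{Z}^m$ by
$$\alpha^B_j:=\begin{cases}\beta_j,&y_j\in B,\\
\beta_j-1,&y_j\notin B.\end{cases}$$
We shall prove the following more precise statement.

\begin{theorem}\label{thmB}
There is a basis $B\in\B(X')$, with $y_1\in B$, such that the monomial
$t^{\alpha^B}$ has a non-zero coefficient in $p_{X\bks B}$.
\end{theorem}

Theorem \ref{thmP} follows at once. Indeed, $y_1\in B$ and (\ref{defbeta})
give $\alpha^B\ge\alpha$ in every coordinate. The polynomial
$q:=D^{\alpha^B-\alpha}p_{X\bks B}$ lies in $\calP_+(X)$ and satisfies
$D^\alpha q(0)\ne0$. Hence the same inequality holds for some $p_Z$.

\subsection{The assignment}

By a {\bf flat} we mean a subspace $F\subset\C^m$ that is spanned by a subset
of $X'$ and satisfies $0<\dim F<m$. We set
\begin{equation}\label{defkappa}
J(F):=\{j\mid y_j\in F\},\qquad
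\kappa(F):=\#(X\cap F)-\sum_{j\in J(F)}\beta_j.
\end{equation}
Clearly $\#J(F)\le\dim F$. The next lemma is the only place where the condition
$x(j)\ne0$ of Definition \ref{defadm} is needed in full.

\begin{lemma}\label{lemsign}
If $\kappa(F)>0$, then $\#J(F)<\dim F$.
\end{lemma}

\begin{proof}
Suppose that $\#J(F)=\dim F$, so that $F=\Span\{y_j\mid j\in J(F)\}$. A vector
of $X_j$ has a non-zero $j$th entry, hence can lie in $F$ only if $j\in J(F)$.
Thus $\#(X\cap F)\le\sum_{j\in J(F)}\#X_j$, i.e., $\kappa(F)\le0$.
\end{proof}

\subsection{Logarithmic forms}

Let $U\subset\mathbb{P}^d$ be the complement of the hyperplanes $\{p_x=0\}$,
$x\in X'$. Each flat $F$ defines the linear subvariety
$$L_F:=\{[t]\in\mathbb{P}^d\mid x\cdot t=0,\ \forall x\in F\},$$
of codimension $\dim F$. We blow up the subvarieties $L_F$ (more precisely,
their strict transforms) in order of increasing dimension. We use three known
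results about this situation.

\begin{theorem}[\cite{DP}]
The resulting variety $W$ is smooth and projective, and $W\to\mathbb{P}^d$ is
an isomorphism over $U$. The complement $E:=W\bks U$ is a simple normal
crossing divisor. It has one irreducible component $E_F$ for each flat $F$.
\end{theorem}

We regard $W$ as a complex manifold, and write $\Omega^q(\log E)$ for the sheaf
of $q$-forms with logarithmic poles along $E$.

\begin{theorem}[{\cite[Corollaire 3.2.13]{D2}}]\label{thmD}
For every $l$,
$$\dim H^l(U,\C)=\sum_{q+r=l}\dim H^r(W,\Omega^q(\log E)).$$
\end{theorem}

\begin{theorem}[\cite{Br}]\label{thmBr}
Let $A=\bigoplus_lA^l$ be the algebra of forms on $U$ that is generated by the
forms $\dlog(p_x/t_1)$, $x\in X'$. Passing to cohomology classes gives
isomorphisms $A^l\to H^l(U,\C)$.
\end{theorem}

\begin{lemma}[\cite{ESV}]\label{lemvanish}
For every $q$, we have $H^0(W,\Omega^q(\log E))=A^q$, and
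$H^r(W,\Omega^q(\log E))=0$ for $r>0$.
\end{lemma}

\begin{proof}
The divisor of $p_x/t_1$ on $W$ is supported on $E$, hence
$A^l\subset H^0(W,\Omega^l(\log E))$. By Theorem \ref{thmBr}, this subspace
already accounts for the whole sum in Theorem \ref{thmD}.
\end{proof}

We next compute some orders of vanishing. Put
$$\omega:=\sum_{j=1}^m(-1)^{j-1}t_j\,
dt_1\wedge\cdots\wedge\widehat{dt_j}\wedge\cdots\wedge dt_m.$$
For non-zero vectors $b_1,\ldots,b_m$ we have
\begin{equation}\label{wedge}
\dlog\frac{p_{b_2}}{p_{b_1}}\wedge\cdots\wedge\dlog\frac{p_{b_m}}{p_{b_1}}
=\det(b_1,\ldots,b_m)\,\frac{\omega}{p_{b_1}\cdots p_{b_m}}.
\end{equation}
(If the vectors are dependent, both sides vanish. Otherwise, use the $p_{b_j}$
as coordinates.) The two objects that matter to us are
$$\Phi:=\frac{p_X}{t^\beta},\qquad
\theta:=\frac{\omega}{t_1\cdots t_m}
=\dlog\frac{t_2}{t_1}\wedge\cdots\wedge\dlog\frac{t_m}{t_1}.$$
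Since $\#X=|\beta|$, $\Phi$ is a rational function on $W$. Both $\Phi$ and
$\theta$ are regular and nowhere zero on $U$.

\begin{lemma}\label{lemorder}
For every flat $F$,
$$\ord_{E_F}\Phi=\kappa(F),\qquad \ord_{E_F}\theta=\dim F-1-\#J(F).$$
\end{lemma}

\begin{proof}
Let $r:=\dim F$. Choose a basis $b_1,\ldots,b_m$ of $\C^m$ whose first $r$
members span $F$, and let $u_i:=p_{b_i}/p_{b_m}$, $1\le i\le d$. At a general
point of $E_F$, the functions
$$u_1,\quad u_2/u_1,\ \ldots,\ u_r/u_1,\quad u_{r+1},\ \ldots,\ u_d$$
give local coordinates, and $E_F=\{u_1=0\}$. Therefore, for $x\ne0$, the
function $p_x/p_{b_m}$ has order $1$ along $E_F$ if $x\in F$, and order $0$
otherwise. This proves the first formula. The form $\omega/p_{b_m}^m$ is a
non-zero constant multiple of $du_1\wedge\cdots\wedge du_d$, which has order
$r-1$. Dividing it by $\prod_j(t_j/p_{b_m})$ gives the second formula.
\end{proof}

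\subsection{Proof of Theorem \ref{thmB}: changing the assignment}

Every integer assignment $a$ on the flats defines a complex of sheaves of
meromorphic forms on $W$,
$$\calK(a):=\Omega^\bullet(\log E)\otimes
\mathcal{O}_W\Big(-\sum_Fa(F)E_F\Big),$$
whose differential is the usual exterior derivative. If $a\le a'$, then
$\calK(a')\subset\calK(a)$. The following lemma goes back to Deligne \cite{D1};
we include its short proof.

\begin{lemma}\label{lemshift}
Let $a'$ be obtained from $a$ by adding $1$ to the value at one flat $F$. If
$a(F)\ne0$, then the inclusion $\calK(a')\subset\calK(a)$ is a
quasi-isomorphism.
\end{lemma}

\begin{proof}
The quotient $\calK(a)/\calK(a')$ is supported on $E_F$. Near a point of $E_F$,
choose coordinates with $E=\{z_1\cdots z_l=0\}$ and $E_F=\{z_1=0\}$. Local
sections of $\calK(a)$ are sums of forms
$$\sigma=g\,z_1^{a_1}\cdots z_l^{a_l}\,\tau.$$
Here $g$ is holomorphic, $a_1=a(F)$, the other $a_i$ are the values of $a$ at
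the other components through the point, and $\tau$ is a wedge product of some
of the forms
$$dz_1/z_1,\ \ldots,\ dz_l/z_l,\quad dz_{l+1},\ \ldots,\ dz_d.$$
The contraction $\iota$ with the vector field $z_1\partial/\partial z_1$
preserves both complexes. By Cartan's formula,
$$(d\iota+\iota d)\sigma
=\Big(a(F)\,g+z_1\frac{\partial g}{\partial z_1}\Big)
z_1^{a_1}\cdots z_l^{a_l}\,\tau\equiv a(F)\,\sigma \pmod{\calK(a')}.$$
So multiplication by the non-zero number $a(F)$ is null-homotopic on each stalk
of the quotient, and the quotient is exact.
\end{proof}

We apply this to $\kappa$ and to its truncation
$$\bar\kappa(F):=\min\{\kappa(F),1\}.$$
The point is that $\theta$ is a section of $\calK(\bar\kappa)$, while the
cohomology of $\calK(\kappa)$ is computed by products of linear forms.

\begin{proposition}\label{propclass}
There is $\eta\in A^d$ such that $\Phi\eta$ and $\theta$ have the same class in
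$H^d(U,\C)$.
\end{proposition}

\begin{proof}
A meromorphic $d$-form that is regular on $U$ is a global section of
$\calK(a)^d$ exactly when its order along each $E_F$ is at least $a(F)-1$. By
Lemma \ref{lemorder}, $\ord_{E_F}\theta\ge-1$ for all $F$. By Lemmas
\ref{lemsign} and \ref{lemorder}, $\ord_{E_F}\theta\ge0$ whenever
$\kappa(F)>0$. Thus $\theta$ is a global section of $\calK(\bar\kappa)^d$.
Being of top degree, it defines a hypercohomology class in
$\HH^d(W,\calK(\bar\kappa))$.

One passes from $\bar\kappa$ to $\kappa$ by repeatedly adding $1$ to a value
that is already positive. By Lemma \ref{lemshift}, the map
\begin{equation}\label{iso}
\HH^d(W,\calK(\kappa))\longrightarrow\HH^d(W,\calK(\bar\kappa))
\end{equation}
is therefore an isomorphism.

By Lemma \ref{lemorder}, $\calK(\kappa)^q=\Phi\cdot\Omega^q(\log E)$ for every
$q$. Lemma \ref{lemvanish} then shows that these sheaves have no higher
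cohomology, and that their global sections are $\Phi A^q$. Consequently, every
class in $\HH^d(W,\calK(\kappa))$ is represented by a form $\Phi\eta$ with
$\eta\in A^d$. In view of (\ref{iso}), we can choose $\eta$ so that $\Phi\eta$
and $\theta$ define the same class in $\HH^d(W,\calK(\bar\kappa))$.

Finally, we restrict to $U$. There $\calK(\bar\kappa)$ is the holomorphic
de Rham complex, whose hypercohomology is $H^\bullet(U,\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
For $\rho>0$, consider the real torus
$$T:=\{[t]\mid t_1=1,\ |t_j|=\rho^{\,j-1},\ 2\le j\le m\}.$$
If $\rho$ is small, then in each $p_x$, $x\in X'$, the first non-zero term
dominates the others on $T$. Hence $T\subset U$. By Proposition
\ref{propclass},
$$\int_T\Phi\eta=\int_T\theta=(2\pi\sqrt{-1})^d\ne0.$$
By (\ref{wedge}), $\eta$ is a linear combination of the forms $\omega/p_B$ with
$y_1\in B\in\B(X')$. So $\int_T\Phi\,\omega/p_B\ne0$ for one such $B$. Now,
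$$\Phi\,\frac{\omega}{p_B}
=\frac{p_{X\bks B}\;t_1\cdots t_m}{t^\beta\prod_{y_j\in B}t_j}\,\theta
=\frac{p_{X\bks B}}{t^{\alpha^B}}\,\theta.$$
The last fraction is a homogeneous Laurent polynomial of degree $0$. The
integral over $T$ is thus $(2\pi\sqrt{-1})^d$ times its constant term, which is
the coefficient of $t^{\alpha^B}$ in $p_{X\bks B}$.
\end{proof}

\begin{example}[Continuation of Example \ref{eg1}]
Here $\beta=(1,2)$ and $W=\mathbb{P}^1$. The assignment $\kappa$ equals $1$ on
the lines spanned by $x_1$ and by $x_2$, and equals $-1$ on the two coordinate
lines. With $z:=t_2/t_1$, we have $\Phi=(1-z^2)/z$ and $\theta=dz/z$. The
identity
$$\theta=-\Phi\,\dlog(1-z)-dz$$
exhibits the form $\eta$ of Proposition \ref{propclass}. It corresponds to
$B=\{y_1,x_2\}$, for which $p_{X\bks B}=p_{x_1}p_{x_3}$ and $\alpha^B=(1,1)$.
\end{example}

\section{Construction of an uncovered point}

From now on, $\K$ has characteristic zero. Each of our statements involves only
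finitely many elements of $\K$. The field that they generate embeds in $\C$, so
in the proofs we may take $\K=\C$.

Fix a box $S=S_1\times\cdots\times S_n$, vectors $a_1,\ldots,a_m\in\K^n$ (with
$m\ge1$), and finite non-empty sets $C_1,\ldots,C_m\subset\K$. We look for a
point $v\in S$ such that
\begin{equation}\label{avoid}
a_j\cdot v\notin C_j,\qquad j=1,\ldots,m.
\end{equation}
Write $[m]:=\{1,\ldots,m\}$. For $J\subset[m]$, let
$$N(J):=\{i\mid a_j(i)\ne0\text{ for some }j\in J\}$$
be the set of variables that $J$ involves, and define the {\bf surplus}
\begin{equation}\label{defdelta}
\delta(J):=\sum_{i\in N(J)}(\#S_i-1)-\sum_{j\in J}(\#C_j+1).
\end{equation}

\begin{theorem}\label{thmavoid}
Assume that $\delta(J)\ge0$ for every proper subset $J$ of $[m]$, and that
$\delta([m])\ge-1$. Then some $v\in S$ satisfies (\ref{avoid}).
\end{theorem}

\begin{proof}
Put $\alpha_j:=\#C_j$, and define $\beta$ by (\ref{defbeta}). Let
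$x_i:=(a_1(i),\ldots,a_m(i))\in\C^m$, and let $X$ consist of $\#S_i-1$ copies
of $x_i$, for each $i$. By our assumption, for every $J\subset[m]$, at least
$\sum_{j\in J}\beta_j$ members of $X$ have a non-zero entry in some coordinate
$j\in J$. Hall's marriage theorem, applied with $\beta_j$ copies of each $j$,
shows that $X$ is $\alpha$-admissible.

By Theorem \ref{thmP}, there are integers $0\le\gamma_i\le\#S_i-1$ such that
$$D^\alpha\Big(\prod_i(x_i\cdot t)^{\gamma_i}\Big)\Big|_{t=0}\ne0.$$
In particular, $|\gamma|=|\alpha|$. The left side is the derivative
$D_t^\alpha D_v^\gamma$ of $\exp\big(\sum_{i,j}a_j(i)\,t_jv_i\big)$ at $t=0$,
$v=0$. Differentiating in the other order, we obtain
$$D^\gamma\Big(\prod_j(a_j\cdot v)^{\alpha_j}\Big)\Big|_{v=0}\ne0.$$
Consequently, the polynomial
$$f(v):=\prod_{j=1}^m\prod_{c\in C_j}(a_j\cdot v-c)$$
has degree $|\gamma|$, and its coefficient of $v^\gamma$ is non-zero.

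Choose $\gamma_i+1$ points in each $S_i$, and let $\lambda$ be the tensor
product of the divided differences at these points. It is a linear combination
of evaluations at points of $S$. It maps $v^\gamma$ to $1$. It annihilates
every other monomial of degree at most $|\gamma|$, since such a monomial has
degree less than $\gamma_i$ in some variable $v_i$. So $\lambda f\ne0$, and $f$
does not vanish identically on $S$.
\end{proof}

\begin{example}[Continuation of Example \ref{eg1}]
Take $S=\{-1,1\}^3$, and let $a_1=(1,1,0)$ and $a_2=(1,-1,1)$ be the rows of
$X$. If $C_1$ and $C_2$ are singletons, then $\delta(\{1\})=0$,
$\delta(\{2\})=1$ and $\delta(\{1,2\})=-1$. So no two planes with these normals
cover $S$. If the third variable is deleted, the last surplus drops to $-2$,
and the lines $v_1\pm v_2=0$ do cover $\{-1,1\}^2$. Thus the constant $-1$ in
Theorem \ref{thmavoid} cannot be lowered.
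\end{example}

\section{Essential covers}

\subsection{Proof of Theorem \ref{thmmain}}

We group the hyperplanes of the cover into their parallel classes, and write
the $j$th class as
$$\{v\mid a_j\cdot v=c\},\qquad c\in C_j.$$
Then $k=\sum_j\#C_j$, and $N([m])=\{1,\ldots,n\}$ by property (iii). Hence
$$\delta([m])=\sum_{i=1}^n(\#S_i-1)-k-m.$$
Since $\delta(\emptyset)=0$, Theorem \ref{thmmain} is the case $J=\emptyset$ of
the following result.

\begin{proposition}
For an essential cover, $\delta([m])\le\delta(J)-2$ for every proper subset $J$
of $[m]$.
\end{proposition}

\begin{proof}
It suffices to treat a set $J$ that minimizes $\delta$ among the proper subsets
of $[m]$. Suppose that $\delta([m])\ge\delta(J)-1$.

By property (ii), there is $u\in S$ that lies on no hyperplane of the classes
in $J$. We freeze the variables in $N(J)$ at their values in $u$. Whatever
values the other variables take, the resulting point still avoids the classes
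in $J$.

The classes $j\notin J$ now impose conditions of the form (\ref{avoid}) on the
box $\prod_{i\notin N(J)}S_i$. Here $a_j$ is restricted to the remaining
coordinates, and $C_j$ is translated. In this new system, the surplus of a set
$J'\subset[m]\bks J$ is
$$\sum_{i\in N(J')\bks N(J)}(\#S_i-1)-\sum_{j\in J'}(\#C_j+1)
=\delta(J\cup J')-\delta(J).$$
If $J'\ne[m]\bks J$, this is non-negative by the choice of $J$. If
$J'=[m]\bks J$, it is at least $-1$ by our supposition. Theorem \ref{thmavoid}
thus provides values of the remaining variables that avoid all the classes
outside $J$. We have found a point of $S$ on none of the hyperplanes, contrary
to property (i).
\end{proof}

\subsection{Sharpness, and proof of Corollary \ref{cormain}}

An affine change of each variable replaces $\{0,1\}^n$ by $\{-1,1\}^n$ and
preserves essential covers. The next example contains the upper bound of
\cite{LR05}.

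\begin{example}\label{egsharp}
Let $k\ge2$ and $1\le m\le k$. Put $s:=k-m$ and $n:=2(m-1)+s=k+m-2$. Consider
the $k$ hyperplanes
\begin{align*}
v_{2j-1}-v_{2j}&=0,&&j=1,\ldots,m-1,\\
v_1+\cdots+v_n&=c,&&c=-s,\ -s+2,\ \ldots,\ s.
\end{align*}
They form $m$ parallel classes and involve all the variables. If
$v\in\{-1,1\}^n$ avoids the first $m-1$ hyperplanes, then each pair
$v_{2j-1},v_{2j}$ sums to zero. Such a $v$ lies on exactly one of the remaining
hyperplanes, and each of those arises in this way. Next, let the $j$th pair be
$(1,1)$, the other pairs $(1,-1)$, and the last $s$ coordinates $1$. This point
has coordinate sum $s+2$, hence lies only on the $j$th hyperplane. So the cover
is essential, and equality holds in (\ref{mainineq}).
\end{example}

\begin{proof}[Proof of Corollary \ref{cormain}]
An essential cover of $\{0,1\}^n$ of size $k$ has $m\le k$. So Theorem
\ref{thmmain} gives $n\le2k-2$, i.e., $k\ge\lceil n/2\rceil+1$. Example
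\ref{egsharp} attains this bound, with $s=0$ if $n$ is even and $s=1$ if $n$ is
odd.
\end{proof}

Equality occurs on larger boxes as well. If $S_1=S_2$ is the set of the $k$th
roots of unity, $k\ge2$, then the $k$ lines $v_1=\zeta v_2$, $\zeta\in S_1$,
partition $S_1\times S_2$. Both sides of (\ref{mainineq}) equal $2k-2$.

\subsection{Further consequences}

We first remove the restriction to hyperplanes. An affine subspace
{\it involves} the $i$th variable if it is not invariant under translation along
the $i$th axis.

\begin{corollary}
Suppose that $k$ proper affine subspaces of $\K^n$ cover $\{0,1\}^n$, and that
none of them can be omitted. Then together they involve at most $2k-2$
variables.
\end{corollary}

\begin{proof}
Let $L$ be one of the subspaces, and consider the vector space of affine
functions that vanish on $L$. Vanishing at a given vertex outside $L$ defines a
proper subspace of it. So does having coefficient zero at a given variable that
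$L$ involves. Since $\K$ is infinite, some function avoids all these subspaces.
Its zero set is a hyperplane that contains the same vertices as $L$ and
involves the same variables. Replace each $L$ by such a hyperplane, discard the
unused variables, and apply Theorem \ref{thmmain}.
\end{proof}

Kahn conjectured (see \cite{Yu1}) that, for every invertible $m\times m$ matrix
$M$, the matrix $(M\ M)$ has an $m\times m$ submatrix with non-zero permanent.
The conjecture is stated over every field. Our method gives the case of
characteristic zero only, since Lemma \ref{lemshift} divides by the integers
$a(F)$.

\begin{corollary}
If $M$ and $M'$ are invertible $m\times m$ matrices over $\K$, then $(M\ M')$
has an $m\times m$ submatrix with non-zero permanent.
\end{corollary}

\begin{proof}
Each of the two determinants has a non-zero term in its expansion. Hence the
multiset $X$ of the $2m$ columns is $\alpha$-admissible for
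$\alpha=(1,\ldots,1)$. For this $\alpha$, the number $D^\alpha p_Z(0)$ is the
permanent of $Z$ if $\#Z=m$, and is zero otherwise. Now apply Theorem
\ref{thmP}.
\end{proof}

\end{document}
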